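\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\overline{\mathbb{Q}}_p}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\gr}{\operatorname{gr}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\st}{\mathrm{st}}
\newcommand{\cris}{\mathrm{cris}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bM}{\mathbf{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}

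\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defi}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}

\begin{document}

\title[Open images in families of compatible systems]{On open images and points of large local degree in families of compatible systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\cX\to S$ be a smooth projective family over $\Q$ with quasi-finite period map and absolutely simple monodromy of level at least three. Fix a large prime $p$. We prove that, outside the positive-dimensional Hodge locus, the $p$-adic monodromy group drops to a smaller reductive group at only finitely many closed points with a $p$-adic place of given large degree. The base has any dimension, and no integrality or good reduction hypothesis is imposed on the points. For hypersurfaces we also exclude non-reductive groups. For example, over a number field $K$ of large prime degree and for a positive density of primes $p$, all but finitely many quintic threefolds with field of moduli $K$, outside a fixed proper closed subset of the moduli space, have open $p$-adic image in $\mathrm{GSp}_{204}(\Q_p)$.
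\end{abstract}

\maketitle

\section{Introduction}\label{s1}

\subsection{Compatible systems in a family}\label{s1.1}
The cohomology of a smooth projective variety over a number field gives a compatible system of Galois representations \cite{De74}. A question of Serre asks whether the algebraic monodromy groups of its members have a common model. B\"ockle and Hui \cite{BH26} have constructed such a model for the maximal potentially abelian quotients. When the variety moves in a family, there is a candidate for the rest of the group, namely the monodromy group of the family. The problem is then to decide for which fibres the Galois image is this large.

Let $S$ be a smooth, geometrically connected, quasi-projective variety over $\Q$ of dimension $s>0$. Let $\pi:\cX\to S$ be smooth and projective with geometrically connected fibres, and fix $n\geq0$. The Lie algebras of the algebraic monodromy groups of $R^n\pi_*\Q$ form a variation of Hodge structure
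\[
\fm\subset\End(R^n\pi_*\Q)
\]
of weight zero. It has a $p$-adic realization $\fm_p$, which is a lisse sheaf on $S$. A closed point $x\in S$ with residue field $\Q(x)$ thus gives a representation
\[
\rho_{x,p}:\Gal_{\Q(x)}\to\Aut(\fm_{p,x}).
\]
Write $\bG_{x,p}$ for the Zariski closure of the image. We call $x$ \emph{$p$-generic} if $\dim\bG_{x,p}=\dim\fm$, and \emph{$p$-exceptional} otherwise.

Generic points exist by Hilbert's irreducibility theorem, as observed by Serre \cite{Se81} and Terasoma \cite{Te85}. If $S$ is a curve, Cadoret and Tamagawa \cite{CT13} proved that the exceptional points of bounded degree are finite in number. Their proof rests on the Mordell--Lang theorem of Faltings. In higher dimension, Cadoret \cite{Ca23} conjectures that these points are not Zariski dense and relates this to the Bombieri--Lang conjecture. On the Hodge side, Baldi, Klingler and Ullmo \cite{BKU24} conjecture that the Hodge locus is algebraic in level at least three. They prove this for its positive-dimensional part and leave the isolated points open. See \cite{MP12} and \cite{BBU26} for results on the existence and density of other kinds of generic points.

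\subsection{Points of large local degree}\label{s1.2}
We impose the following conditions.
\begin{enumerate}[(M1)]
\item The fibres of $\fm\otimes\C$ are simple Lie algebras.
\item The period map of $\fm$ is non-constant on every irreducible curve in $S_\C$.
\item The level is at least three, that is, $F^3\fm\neq0$.
\end{enumerate}
Let $Z\subset S$ be the union of the positive-dimensional components of the Hodge locus of $\fm$. It is a proper closed subset by \cite{BKU24}, and it is defined over $\Q$ (subsection \ref{s2.3}).

For a filtered vector space $U$, put $\deg U=\sum_i i\dim\gr^iU$. The next condition involves only $s$ and the filtered Lie algebra given by one fibre of $\fm\otimes\C$.
\begin{enumerate}
\item[(P)] If $\fu\neq0$ is the nilradical of a parabolic subalgebra, $\fu\cap F^2=0$ and $\deg\fu\geq0$, then $\dim(\fu\cap F^1)>s$.
\end{enumerate}
The \emph{degree} of a place $v|p$ of a number field $K$ means $[K_v:\Q_p]$.

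\begin{thm}\label{main1}
Assume \textup{(M1)--(M3)}. There are an integer $f_0$ and a finite set $\Sigma$ of primes, depending only on $\pi$ and $n$, such that the following hold for all primes $p\notin\Sigma$ and all $f_1\geq f_0$.
\begin{enumerate}[(i)]
\item There are only finitely many closed points $x\in S\smallsetminus Z$ such that $\Q(x)$ has a place above $p$ of degree in $[f_0,f_1]$ and $\bG_{x,p}$ lies in a reductive subgroup of $\Aut(\fm_{p,x})$ of dimension less than $\dim\fm$.
\item Assume also \textup{(P)}. There are only finitely many $p$-exceptional $x\in S\smallsetminus Z$ such that all places of $\Q(x)$ above $p$ have degree in $[f_0,f_1]$. For points such that $\Q(x)$ has no CM subfield, one such place suffices.
\end{enumerate}
\end{thm}

Reductive groups need not be connected here. In particular, (i) applies to the exceptional points at which $H^n(\cX_{\overline x},\Q_p)$ is semisimple. The fields $\Q(x)$ may vary, and the fibres may have arbitrary reduction at every prime, including $p$.

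Call a number field $K$ \emph{$f_0$-long} if some element of $\Gal_\Q$ has all its orbits on $\Hom(K,\overline\Q)$ of length at least $f_0$. A field of degree $N\geq f_0$ is $f_0$-long if it is cyclic, if $N$ is prime, or if its Galois closure has group $S_N$. By the Chebotarev density theorem, a positive density of primes then have all their places in $K$ of degree in $[f_0,N]$. This gives the following.

\begin{cor}\label{cor1}
Assume \textup{(M1)--(M3)} and \textup{(P)}, and let $K$ be $f_0$-long. For each $p$ in a set of primes of positive density, all but finitely many $x\in S\smallsetminus Z$ with $\Q(x)\simeq K$ are $p$-generic.
\end{cor}

\subsection{Hypersurfaces}\label{s1.3}
Let $S_{n,d}$ be the moduli space of smooth hypersurfaces of degree $d$ in $\mathbb P^{n+1}$ without non-trivial linear automorphisms. Suppose that
\begin{equation}\label{range}
n\geq3,\qquad (n+2)(d-2)\geq
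\begin{cases}3d&\text{if $n$ is odd},\\ 4d&\text{if $n$ is even}.\end{cases}
\end{equation}
This is the range of \cite[Corollary 1.6]{BKU24}. It contains the quintic threefolds and all pairs with $n\geq3$ and $d\geq6$. Let $b$ be the primitive middle Betti number, and let $\bG\subset\mathrm{GL}_{b,\Q}$ be the similitude group of the intersection form on primitive cohomology.

\begin{thm}\label{main2}
In the range \eqref{range}, the universal family over $S_{n,d}$ satisfies \textup{(M1)--(M3)} and \textup{(P)}. Let $K$ be $f_0$-long, and let $p\notin\Sigma$ be a prime whose places in $K$ all have degree at least $f_0$. Then the following hold for the fibre $X$ at all but finitely many $x\in S_{n,d}\smallsetminus Z$ with $\Q(x)\simeq K$.
\begin{enumerate}[(i)]
\item The image of $\Gal_K$ on $H^n_{\mathrm{prim}}(X_{\overline K},\Q_p)$ is open in $\bG(\Q_p)$. In particular, this representation is semisimple.
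\item The $p$-adic Tate conjecture holds for $X^k$, for all $k$ if $n$ is odd and for $k<b$ if $n$ is even.
\end{enumerate}
\end{thm}

\begin{remark}
These results fall short of the conjectures in subsection \ref{s1.1} in two ways. They say nothing about points of small degree, such as $\Q$-points. Also, the finite exceptional set depends on $p$, so we do not obtain a common model at all primes. By \cite{Se81} and \cite{Hu13}, Theorem \ref{main2}(i) does give the rank and semisimple rank of $\bG$ at every prime. For the transport of Zariski density to a density one set of primes, see \cite{HZ24}.
\end{remark}

Our method descends from Lawrence and Venkatesh \cite{LV20}, who study $S$-integral points. From them we take the combination of $p$-adic period maps with the Ax--Schanuel theorem \cite{BT19}, the use of the semilinear Frobenius at a place of large degree, and the use of purity to control subrepresentations. That level three forces atypical intersections is the insight of \cite{BKU24}. Without integrality, Faltings' finiteness lemma for Galois representations is not available, and the points may approach the boundary $p$-adically. We handle both problems by considering $r$ local conjugates of a point at once. The unknown monodromy group and the $p$-adic logarithms at the boundary then cost a number of parameters independent of $r$, while each conjugate imposes an excess condition.

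\subsection{Organization of the article}\label{s1.4}
Section \ref{s2} collects facts on the monodromy Lie algebra, its subalgebras and its Hodge locus. Section \ref{s3} derives from the Ax--Schanuel theorem a lower bound on the number of parameters just mentioned. Section \ref{s4} describes the $p$-adic periods on residue discs that meet the boundary. Theorems \ref{main1} and \ref{main2} are proved in sections \ref{s5} and \ref{s6}.

\section{Basic definitions and constructions}\label{s2}
Conditions (M1)--(M3) are in force until the end of section \ref{s5}. We also write $\fm$ for a fibre of $\fm$ over an algebraically closed field of characteristic zero, and $\bM$ for its adjoint group. The \emph{monodromy} of an irreducible variety means the identity component of the algebraic monodromy group of its smooth locus.

\subsection{Realizations of $\fm$}\label{s2.1}
Choose a connected finite \'etale cover $S_1\to S_{\overline\Q}$ on which the algebraic monodromy group of $R^n\pi_*\Q$ is connected. This group is semisimple \cite[\S4.2]{De71}, so $\fm$ is the annihilator of its invariants in the tensor powers of $H^n$. By the theorem of the fixed part \cite[\S4.1]{De71}, the invariants in $(H^n)^{\otimes k}$ are the K\"unneth components of the classes restricted from a smooth compactification of the $k$-th fibre power of $\cX_{S_1}$.

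This description makes sense in \'etale and de Rham cohomology and does not depend on $S_1$. It therefore defines $\fm_p$ and a flat filtered bundle $\fm_{\dR}$ on $S$, both over $\Q$. The $p$-adic comparison isomorphism respects restriction maps and products. Hence
\begin{equation}\label{comp}
D_{\dR}(\fm_{p,x})=\fm_{\dR,x}
\end{equation}
as filtered Lie algebras, for every point $x$ of $S$ over a finite extension of $\Q_p$.

\subsection{Atypical pairs}\label{s2.2}
\begin{defi}
An \emph{admissible pair} $(\fh,F)$ consists of a proper subalgebra $\fh\subset\fm$ and a filtration $F$ of $\fm$, subject to two conditions. The subalgebra $\fh$ is semisimple, Levi or parabolic. The filtration $F$ is split by a cocharacter of the connected subgroup $\bH\subset\bM$ with Lie algebra $\fh$, and $(\fm,F)$ is isomorphic to a fibre with its Hodge filtration. Put
\[
c(\fh,F)=\dim\fm/(\fh+F^0),\qquad c'(\fh,F)=\dim\fm/(\fh+F^{-1}).
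\]
The pair is \emph{atypical} if $c'(\fh,F)>0$ or $c(\fh,F)>s$.
\end{defi}

The number $c(\fh,F)$ is the codimension of the orbit $\bH\cdot F$ in the flag variety $\bM\cdot F$.

\begin{lem}\label{pairs}
\begin{enumerate}[(i)]
\item Only finitely many $\bM$-conjugacy classes of $\fh$ occur in admissible pairs. For each $\fh$, only finitely many $\bH$-orbits of $F$ occur.
\item An admissible pair with $\fh$ semisimple or Levi is atypical.
\item Assume \textup{(P)}. An admissible pair with $\fh$ parabolic is atypical if the nilradical $\fu$ of $\fh$ satisfies $\deg\fu\geq0$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The first assertion is clear for Levi and parabolic subalgebras, and it is \cite{Ri67} for semisimple ones. The second holds because a maximal torus of $\bH$ has only finitely many cocharacters with prescribed weights on $\fm$.

(ii) The Killing form is non-degenerate on $\fh$, so $\fm=\fh\oplus\fp$ with $\fp=\fh^\perp$. A splitting cocharacter in $\bH$ grades both summands, and the weights on $\fp$ are symmetric about zero. Suppose that $c'=0$. Then these weights lie in $\{-1,0,1\}$. An element of $\fm$ of weight at least $3$ thus lies in $\fh$ and commutes with $\fp$. By (M3), the ideal $\{X\in\fh:[X,\fp]=0\}$ of $\fm$ is non-zero. It is proper, which contradicts (M1).

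(iii) The orthogonal complements of $\fh$, $F^0$ and $F^{-1}$ are $\fu$, $F^1$ and $F^2$. So $c=\dim(\fu\cap F^1)$ and $c'=\dim(\fu\cap F^2)$, and the assertion is (P).
\end{proof}

\subsection{The Hodge locus and linked points}\label{s2.3}
We use two results from Hodge theory. First, the monodromy of a polarizable integral variation is normal in its generic Mumford--Tate group, and it is trivial only if the period map is constant \cite{De71}, \cite{An92}. Second, in level at least three, the strict special subvarieties on which every simple factor of the period map is non-constant have only finitely many maximal elements \cite[Theorem 1.5]{BKU24}.

The generic Mumford--Tate group of $\fm$ preserves the bracket, so it is $\bM$. By (M1), (M2) and the first result, $Z$ is the union of the positive-dimensional irreducible subvarieties of $S_\C$ whose monodromy is smaller than $\bM$. This property can be read from $\fm_p$. Hence $Z$ is stable under $\Aut(\C)$ and is defined over $\Q$.

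\begin{lem}\label{linked}
There are an integer $B$ and a reflexive symmetric relation on $S(\C)$, called being \emph{linked}, with the following properties.
\begin{enumerate}[(i)]
\item Each point is linked to at most $B$ points.
\item Let $Y\subset S_\C^r$ be irreducible. Suppose that each of its $r$ projections has positive dimension and is not contained in $Z$, and that $Y$ has a point whose coordinates are pairwise unlinked. Then the monodromy of $\bigoplus_j\mathrm{pr}_j^*\fm$ on $Y$ is $\bM^r$.
\end{enumerate}
\end{lem}

\begin{proof}
Apply the second result to $\mathrm{pr}_1^*\fm\oplus\mathrm{pr}_2^*\fm$ on $S_\C^2$. Among the maximal elements it provides, let $R_1,\dots,R_e$ be those with neither projection contained in $Z$. Call $x$ and $x'$ linked if $x=x'$ or if $(x,x')$ or $(x',x)$ lies on some $R_i$.

The monodromy of $R_i$ is a proper subgroup of $\bM^2$ that surjects onto both factors. By Goursat's lemma it is the graph of an automorphism. The monodromy of any irreducible subvariety of $R_i$ lies in this graph, as one sees on a resolution of $R_i$. On a component of a fibre of either projection it is therefore trivial. By (M2), both projections of $R_i$ are quasi-finite. This proves (i).

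For (ii), let $Y'$ be the closure of the projection of $Y$ to two of the factors. Its monodromy surjects onto each factor of $\bM^2$. If it were a proper subgroup, it would be a graph and hence not normal. Then $Y'$ would lie in a strict special subvariety, and so in some $R_i$. This is excluded by the unlinked point. Finally, a connected subgroup of $\bM^r$ that surjects onto each factor and each pair of factors is all of $\bM^r$, because $\fm$ is simple.
\end{proof}

\section{The Ax--Schanuel theorem on a product}\label{s3}

\subsection{Horizontal intersections}\label{s3.1}
Griffiths transversality makes some of the equations of an orbit redundant.

\begin{lem}\label{horizontal}
Let $(\fh,F)$ be an atypical pair over $\C$. Put $\check D=\bM\cdot F$ and $O=\bH\cdot F$. Let $\Phi:(S(\C),x)\to\check D$ be a germ of a horizontal holomorphic map with $\Phi(x)\in O$. Then $\Phi^{-1}(O)$ contains an analytic germ at $x$ that is cut out by at most $c(\fh,F)-1$ equations.
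\end{lem}

\begin{proof}
Write $c=c(\fh,F)$ and $c'=c'(\fh,F)$. If $c>s$, take the germ $\{x\}$.

Suppose that $c'>0$. Let $T^h$ be the horizontal subbundle of the tangent bundle of $\check D$. By homogeneity, $T^h|_O+TO$ has constant corank $c'$. Choose a local frame of its annihilator and extend it to a vector $\omega$ of $c'$ one-forms near $\Phi(x)$ that annihilate $T^h$. Take local coordinates $(w,u,v)$ with $O=\{u=v=0\}$, where $v$ has $c'$ components and $u$ has $c-c'$ components. Along $O$ the forms $\omega$ are conormal and independent. After reordering the normal coordinates and multiplying $\omega$ by an invertible matrix, we may therefore write
\[
\omega=dv+A\,du+A'\,dw,\qquad A'(w,0,0)=0.
\]
Consider an analytic arc through $x$ on which $u\circ\Phi=0$. Since $\Phi^*\omega=0$, the function $v\circ\Phi$ on the arc solves $\dot v=-A'(w,0,v)\,\dot w$ with initial value $0$. By uniqueness it vanishes identically. By the curve selection lemma, the germ $\{u\circ\Phi=0\}$ lies in $\Phi^{-1}(O)$.
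\end{proof}

\subsection{Counting parameters}\label{s3.2}
We need the following case of the Ax--Schanuel theorem.

\begin{thm}\label{AS}\cite[Theorem 1.1]{BT19}
Let $Y$ be a smooth irreducible complex variety with a polarized integral variation of Hodge structure. Let $\Phi$ be a local period map with values in the flag variety of the monodromy, and let $\Omega$ be a closed subvariety of this flag variety. If $U\subset Y$ is a connected, locally closed complex submanifold that is Zariski dense in $Y$ and satisfies $\Phi(U)\subset\Omega$, then $\dim U\leq\dim Y-\operatorname{codim}\Omega$.
\end{thm}

Let $Y\subset S_\C^r$ be irreducible with monodromy $\bM^r$, and let $y_0\in Y(\C)$. Identify the fibre at each coordinate of $y_0$ with $\fm$. Near $y_0$ we then have period maps $\Phi_j$ to flag varieties $\check D_j$ of $\bM$, for $1\leq j\leq r$. Let $O_j\subset\check D_j$ be the orbit attached to an atypical pair.

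\begin{prop}\label{count}
Let $P$ be a complex variety with morphisms $g_1,\dots,g_r:P\to\bM$. Suppose that there is a morphism
\[
(\gamma,\eta):\Spec\C[[z_1,\dots,z_k]]\to Y\times P
\]
such that $\gamma$ is dominant, $\gamma(0)=y_0$, and the formal map $g_j(\eta)^{-1}\cdot\Phi_j(\gamma)$ factors through $O_j$ for each $j$. Then $\dim P\geq r$.
\end{prop}

\begin{proof}
Near $(y_0,\eta(0))$, consider the analytic set
\[
I=\{(y,q)\in Y\times P:\ \Phi_j(y)\in g_j(q)O_j\ \text{for all }j\}.
\]
The given morphism defines a homomorphism from the local ring of $I$ to a domain, so it factors through an irreducible component $I_0$ of the germ of $I$. Since $\gamma$ is dominant, no non-zero regular function on $Y$ near $y_0$ vanishes on $I_0$. Choose an irreducible representative of $I_0$. Then each of its non-empty open subsets has Zariski dense image in $Y$.

Choose a smooth point $(y,q)$ of $I_0$ that lies on no other component of $I$, such that $y$ is smooth on $Y$ and the projection $I_0\to Y$ has constant rank near $(y,q)$. A small neighbourhood of this point projects onto a Zariski dense submanifold $U\subset Y$. Near $y$, the manifold $U$ contains the intersection of the sets $\Phi_j^{-1}(g_j(q)O_j)$. Let $c_j$ be the codimension of $O_j$. Lemma \ref{horizontal}, applied in each factor, gives
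\begin{equation}\label{lower}
\dim U\geq\dim Y-\sum_j(c_j-1).
\end{equation}
Let $\Omega\subset\prod_j\check D_j$ be the Zariski closure of the union of the products $\prod_jg_j(q')O_j$ over $q'\in P$. Its codimension is at least $\sum_jc_j-\dim P$. By Theorem \ref{AS},
\begin{equation}\label{upper}
\dim U\leq\dim Y-\sum_jc_j+\dim P.
\end{equation}
Comparing \eqref{lower} with \eqref{upper} proves the proposition.
\end{proof}

\section{$p$-adic periods near the boundary}\label{s4}

\subsection{Semistable models}\label{s4.1}
A morphism of projective varieties in characteristic zero with geometrically integral generic fibre becomes semistable after an alteration of the base and a modification of the total space \cite{AK00}, \cite{ALT18}. Semistable means that source and target are smooth and that, \'etale locally, the boundary coordinates of the base pull back to products of disjoint sets of coordinates, the morphism being otherwise smooth.

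Apply this over $\overline\Q$ and use Noetherian induction on $S$. Descend the result to a number field and regard it as a scheme over $\Q$. We obtain the following data.
\begin{itemize}
\item A smooth $\Q$-scheme $T$, possibly disconnected, with a quasi-finite surjection $T\to S$.
\item A smooth projective compactification $\overline T$ with a strict normal crossings divisor $\partial$ disjoint from $T$.
\item A projective semistable morphism $\cX'\to(\overline T,\partial)$, smooth over $T$, with a fibrewise birational morphism $\cX'_T\to\cX_T$.
\end{itemize}
In each realization, $H^n$ of $\cX_T$ is a direct summand of $H^n$ of $\cX'_T$. We may thus view $\fm$ as a Lie algebra of endomorphisms of the latter.

Spread out $\cX'\to(\overline T,\partial)$ over $\Z[1/N]$, with $N$ even, so that it keeps these properties and its logarithmic de Rham cohomology sheaves are locally free. Let $\Sigma$ be the set of prime divisors of $N$. From now on $p\notin\Sigma$.

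\subsection{Horizontal sections}\label{s4.2}
Let $L/\Q_p$ be a finite Galois extension with residue field $\kappa$, and put $L_0=W(\kappa)[1/p]$. By properness, $T(L)$ is covered by finitely many residue discs of $\overline T$. Fix one such disc $\Delta$. Its ring of integral functions is $R=W(\kappa)[[t_1,\dots,t_m]]$, where $\partial$ is given by $t_1\cdots t_a=0$ and $0\leq a\leq m\leq s$. Let $\cO$ be the ring of rigid analytic functions on $\Delta$ over $L_0$.

The logarithmic de Rham cohomology $\cH$ of $\cX'$ over $R$ in degree $n$ is the logarithmic crystalline cohomology of its reduction. It therefore has a horizontal Frobenius over the lift $t_i\mapsto t_i^p$, which is an isomorphism after inverting $p$ \cite{HK94}. By Dwork's trick, $\cH\otimes\cO$ has a basis in which the connection matrix is a combination of the $dt_i/t_i$, $i\leq a$, with constant commuting nilpotent coefficients (see \cite[\S3.6]{Ke07}). Adjoin variables $l_1,\dots,l_a$ with $dl_i=dt_i/t_i$ and $\varphi(l_i)=pl_i$. Then
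\[
E=(\cH\otimes_R\cO[l_1,\dots,l_a])^{\nabla=0}
\]
is an $L_0$-vector space with a semilinear automorphism $\varphi$, and a basis of $E$ is a basis of $\cH\otimes\cO[l]$.

The differential field $\operatorname{Frac}\cO[l]$ has constants $L_0$. Over it, the flat subbundle $\fm_{\dR}$ is thus spanned by a Lie subalgebra $D_\Delta\subset\End(E)$. Two subbundles that agree generically are equal. So we obtain isomorphisms
\[
\ev(t,l):D_\Delta\otimes_{L_0}A\xrightarrow{\ \sim\ }t^*\fm_{\dR}
\]
for every $A$-valued point $t$ of $\Spec\cO\times_{\overline T}T$ and every $l\in A^a$. The operators $N_i=\partial/\partial l_i$ are commuting nilpotent derivations of $D_\Delta$, and
\begin{equation}\label{shift}
\ev(t,l+\lambda)=\ev(t,l)\circ\exp\Big(\sum_i\lambda_iN_i\Big).
\end{equation}
We normalize the $p$-adic logarithm by $\log p=0$. For $y\in T(L)\cap\Delta$, put $\ev_y=\ev(y,(\log t_i(y))_{i\leq a})$.

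\begin{prop}\label{Dst}
For $y\in T(L)\cap\Delta$, the representation $\fm_{p,y}$ of $\Gal_L$ is semistable. Under \eqref{comp}, the map $\ev_y$ identifies $(D_\Delta,\varphi)$ with $(D_{\st}(\fm_{p,y}),\varphi)$.
\end{prop}

\begin{proof}
This is the semistable comparison theorem written in coordinates. The fibre of $\cX'$ over the $\cO_L$-point extending $y$ is proper, log smooth and vertical, with reduction of Cartier type. Choose compatible $p$-power roots $t_i^\flat$ of the $t_i(y)$. The map $\beta:R\to A_{\cris}$ given by $t_i\mapsto[t_i^\flat]$ lifts $y$ and commutes with Frobenius. By crystalline base change, the comparison theorem \cite{Ts99}, \cite{Fa02}, \cite{Ni08} is an isomorphism
\[
H^n(\cX'_{\overline y},\Q_p)\otimes B_{\cris}\simeq\cH\otimes_{R,\beta}B_{\cris}
\]
compatible with Frobenius. An element $\sigma\in\Gal_L$ acts on the right through its action on $B_{\cris}$ followed by parallel transport from $\sigma\beta$ to $\beta$. Over $B_{\dR}$, parallel transport from $\beta$ to $y$ turns this into the de Rham comparison isomorphism.

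Extend $\beta$ to a Frobenius-equivariant map $\cO[l]\to B_{\st}$ by $l_i\mapsto\log[t_i^\flat]$. Horizontal sections are preserved by parallel transport. Hence $\beta(E)$ is fixed by $\Gal_L$, and its image in de Rham cohomology is obtained by setting $t=t(y)$ and $l_i=\log t_i(y)$. It has full dimension, so it is $D_{\st}$. Now pass to endomorphisms and use \eqref{comp}.
\end{proof}

\subsection{Conjugate points}\label{s4.3}
Let $\sigma\in\Gal(L/\Q_p)$, and give the disc $\sigma\Delta$ the conjugate coordinates. Conjugation is a semilinear isomorphism $\sigma:D_\Delta\to D_{\sigma\Delta}$. It is compatible with $\ev_y$ and $\ev_{\sigma y}$, and with the Hodge filtrations at $y$ and $\sigma y$. Choose $k\geq0$ such that $\sigma$ acts on $L_0$ as the $k$-th power of Frobenius. Then
\[
\theta_\sigma=\varphi^k\circ\sigma^{-1}:D_{\sigma\Delta}\to D_\Delta
\]
is a \emph{linear} isomorphism of Lie algebras, and it does not depend on $y$. Let $F_\sigma(y)$ be the filtration of $D_\Delta\otimes L$ obtained from the Hodge filtration at $\sigma y$ by applying $\theta_\sigma\circ\ev_{\sigma y}^{-1}$.

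\begin{lem}\label{conjugates}
Let $\fh\subset\fm_{p,y}$ be a $\Gal_L$-stable subalgebra such that $D_{\dR}(\fh)$ and the Hodge filtration form an atypical pair over $\Qp$. Then $(D_{\st}(\fh),F_\sigma(y))$ is an atypical pair in $D_\Delta\otimes\Qp$ for every $\sigma$.
\end{lem}

\begin{proof}
By Proposition \ref{Dst}, $D_{\st}(\fh)$ is a $\varphi$-stable subalgebra of $D_\Delta$. The semilinear automorphism $\theta_\sigma\circ\sigma=\varphi^k\otimes\sigma$ of $D_\Delta\otimes L$ preserves it and carries the Hodge filtration at $y$ to $F_\sigma(y)$. Admissibility and the numbers $c,c'$ are preserved.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{s5}
Let $B$ be as in Lemma \ref{linked}, and put
\[
r=\dim\fm+s+1,\qquad f_0=Br.
\]
Fix $p\notin\Sigma$, an integer $f_1\geq f_0$, and an isomorphism $\Qp\simeq\C$.

\subsection{A local finiteness statement}\label{s5.1}
Call a place $v|p$ of $\Q(x)$ \emph{atypical} if its decomposition group stabilizes a subalgebra $\fh\subset\fm_{p,x}$ such that $D_{\dR}(\fh)$ and the Hodge filtration form an atypical pair.

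\begin{prop}\label{local}
Only finitely many closed points $x\in S\smallsetminus Z$ have an atypical place of degree in $[f_0,f_1]$.
\end{prop}

\begin{proof}
Suppose that $x_1,x_2,\dots$ are distinct such points.

\emph{Step 1: fixing the discrete data.} The field $\Q_p$ has finitely many extensions of each degree, and the fibres of $T\to S$ have bounded degree. Hence there is one finite Galois extension $L/\Q_p$ such that the atypical place of each $x_\nu$ gives a point of $S(L)$ that lifts to some $y_\nu\in T(L)$. We also denote this point of $S(L)$ by $x_\nu$. Its orbit under $\Gal(L/\Q_p)$ has as many elements as the degree of the place, so at least $Br$. We can therefore choose $\sigma_1,\dots,\sigma_r\in\Gal(L/\Q_p)$ such that the points $\sigma_jx_\nu$ are pairwise unlinked.

Pass to a subsequence along which the $\sigma_j$ and the disc $\Delta$ of $y_\nu$ are constant. We now write $\fm$ for $D_\Delta\otimes\Qp$. By Lemmas \ref{conjugates} and \ref{pairs}(i), after passing to a further subsequence there are fixed orbits $O_1,\dots,O_r$ attached to atypical pairs, and elements $g_\nu\in\bM(\Qp)$, such that
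\begin{equation}\label{oneg}
F_{\sigma_j}(y_\nu)\in g_\nu O_j\qquad(1\leq j\leq r).
\end{equation}
The element $g_\nu$ carries a fixed subalgebra to $D_{\st}(\fh)$. This is why it does not depend on $j$.

\emph{Step 2: an affinoid parameter space.} For $i\leq a$, write $t_i(y_\nu)=\tau_{i,\nu}u_{i,\nu}$, where $\tau_{i,\nu}$ is a non-negative power of $p$ and $|p|<|u_{i,\nu}|\leq1$. The factor $\tau_{i,\nu}$ is fixed by each $\sigma_j$. So
\begin{equation}\label{logs}
t_i(\sigma_jy_\nu)=\tau_{i,\nu}\cdot\sigma_ju_{i,\nu},\qquad\log t_i(\sigma_jy_\nu)=\log\sigma_ju_{i,\nu}.
\end{equation}
Let $b_\nu\in\cO_L^{a+rm}$ be the point with coordinates
\[
\tau_i=\tau_{i,\nu},\quad u_{ij}=\sigma_ju_{i,\nu}\quad(i\leq a),\qquad t_{ij}=\sigma_jt_i(y_\nu)\quad(i>a).
\]
By compactness, we may assume that all $b_\nu$ lie in one closed polydisc of radius $|p|^2$. Let $A$ be its affinoid algebra over a finite extension of $L$ over which the $O_j$ are defined. The functions $\log u_{ij}$ belong to $A$. The formulas $t_i=\tau_iu_{ij}$ for $i\leq a$ and $t_i=t_{ij}$ for $i>a$ define a map $\psi_j$ from the polydisc to $\sigma_j\Delta$.

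The ring $A$ is Noetherian. After passing to a subsequence, the $b_\nu$ are thus Zariski dense in an integral closed subscheme of $\Spec A$. Let $C$ be the open part of this subscheme on which all $\psi_j$ take values in $T$. It contains every $b_\nu$. Let $\Psi_j$ be the family of filtrations of $\fm$ over $C$ obtained from the Hodge filtration by applying
\[
\theta_{\sigma_j}\circ\ev\big(\psi_j,(\log u_{ij})_i\big)^{-1}.
\]
By \eqref{logs}, we have $\Psi_j(b_\nu)=F_{\sigma_j}(y_\nu)$.

Let $Y\subset S^r$ be the Zariski closure of the image of $C$. It is irreducible, and the rational points $(\sigma_jx_\nu)_j$ are dense in it, so it is geometrically irreducible. Each projection of $Y$ contains infinitely many points outside $Z$. By Lemma \ref{linked}(ii), the monodromy of $Y_\C$ is $\bM^r$.

\emph{Step 3: a formal germ.} Consider the reduced scheme
\[
J=\{(b,g)\in C\times\bM:\ g^{-1}\Psi_j(b)\in O_j\ \text{for all }j\}.
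\]
By \eqref{oneg}, it dominates $C$. By generic smoothness, $J$ has a closed point at which $J\to C$ is smooth and whose image is a regular point of $C$. Complete $C$ at that point, extend scalars to $\Qp$, and lift to $J$. We obtain a morphism
\[
(b,g):\Spec\Qp[[z_1,\dots,z_k]]\to J.
\]
A Noetherian local ring embeds in its completion, so the induced morphism $\gamma$ to $Y_{\Qp}$ is dominant.

\emph{Step 4: restoring horizontality.} The series $\tau_i(b)$ is a unit of $\Qp[[z]]$, since $\psi_j$ avoids $\partial$ on $C$. Define the formal logarithm
\[
\lambda_i=\log\big(\tau_i(b)/\tau_i(b(0))\big)\in\Qp[[z]].
\]
For every $j$, the series $\lambda_i+\log u_{ij}$ is a primitive of $\psi_j^*(dt_i/t_i)$. Hence
\[
\ev\big(\psi_j,(\lambda_i+\log u_{ij})_i\big)\circ\theta_{\sigma_j}^{-1}
\]
is a horizontal trivialization of $\gamma^*\mathrm{pr}_j^*\fm_{\dR}$. A formal horizontal trivialization is determined by its value at $z=0$. Under $\Qp\simeq\C$, this one is therefore the Taylor expansion of a complex flat trivialization. Let $\Phi_j$ be the corresponding complex period map, and let $N_{ij}$ be the derivation $N_i$ of $D_{\sigma_j\Delta}$, transported to $\fm$ by $\theta_{\sigma_j}$. By \eqref{shift},
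\[
\Phi_j(\gamma)=\exp\Big(-\sum_i\lambda_iN_{ij}\Big)\Psi_j(b)\ \in\ \exp\Big(-\sum_i\lambda_iN_{ij}\Big)\,g\cdot O_j.
\]
The same $\lambda_1,\dots,\lambda_a$ and the same $g$ serve for all $j$. Thus Proposition \ref{count} applies with $P=\mathbb A^a\times\bM$. It gives $r\leq a+\dim\fm\leq s+\dim\fm$, contrary to the choice of $r$.
\end{proof}

\subsection{Completion of the proof}\label{s5.2}
It remains to show that each point considered in Theorem \ref{main1} has an atypical place of degree in $[f_0,f_1]$. Put $K=\Q(x)$.

Suppose first that $\bG_{x,p}$ lies in a reductive group $\bG'$ of dimension less than $\dim\fm$. If $\bG'^\circ$ is semisimple, put $\bH=\bG'^\circ$. Otherwise let $\bH$ be the centralizer in $\Aut(\fm_{p,x})^\circ$ of the connected centre of $\bG'^\circ$. In both cases $\bH$ contains $\bG_{x,p}^\circ$ and is normalized by $\Gal_K$. Its Lie algebra $\fh$ is proper, and over $\Qp$ it is semisimple or Levi.

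Let $v|p$ be any place. The Hodge filtration is an exact tensor filtration on the fibre functor $D_{\dR}$ of the Tannakian category generated by $\fm_{p,x}|_{\Gal_{K_v}}$. It is split by a cocharacter of the automorphism group of this functor \cite[IV.2]{Sa72}. The Lie algebra of that group is obtained by applying $D_{\dR}$ to the Lie algebra of the local monodromy group, so it lies in $D_{\dR}(\fh)$. The pair is therefore admissible, and $v$ is atypical by Lemma \ref{pairs}(ii). With Proposition \ref{local}, this proves (i).

For (ii), we may now suppose that $\bG_{x,p}$ is not reductive. By the theorem of Borel and Tits \cite{BoT71}, its unipotent radical determines a proper parabolic subalgebra $\fh\subset\fm_{p,x}$ stable under $\Gal_K$. Let $\fu$ be its nilradical. Any two parabolic subgroups share a maximal torus, so $D_{\dR}(\fh)$ and the Hodge filtration form an admissible pair at each $v|p$. Let $e_v$ be the degree of the filtered space $D_{\dR}(\fu|_{\Gal_{K_v}})$.

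The character $\det\fu$ of $\Gal_K$ is Hodge--Tate above $p$. It is thus locally algebraic and comes from an algebraic Hecke character \cite[Chap.~III]{Se98}. Its weight is zero, because $\fu\subset\End H^n$ \cite{De74}. Up to a common sign, its infinity type takes the value $e_v$ at each embedding that induces $v$. The values at complex conjugate embeddings add up to the weight. Hence
\[
\sum_{v|p}[K_v:\Q_p]\,e_v=0,
\]
and $e_v\geq0$ for some $v$. If $K$ has no CM subfield, the infinity type is constant, so $e_v=0$ for all $v$. By Lemma \ref{pairs}(iii), every place with $e_v\geq0$ is atypical. Proposition \ref{local} now gives (ii).\qed

\section{Proof of Theorem \ref{main2}}\label{s6}

\subsection{Conditions (M1)--(M3)}\label{s6.1}
The smooth hypersurfaces without linear automorphisms form a non-empty open set \cite{MM64}, on which $\mathrm{PGL}_{n+2}$ acts freely and properly. The quotient $S_{n,d}$ is smooth and quasi-projective, and the universal hypersurface descends to it as a divisor in a Severi--Brauer scheme.

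Let $V$ be the primitive cohomology of a complex fibre. By \cite{Be86}, we have
\[
\fm=\mathfrak{sp}(V)=\mathrm{Sym}^2V\quad(n\text{ odd}),\qquad\fm=\mathfrak{so}(V)=\textstyle\bigwedge^2V\quad(n\text{ even}).
\]
This gives (M1). Condition (M2) follows from the infinitesimal Torelli theorem \cite{Gr69}.

Shift the Hodge grading of $V$ so that it is symmetric about zero, and call its indices weights. Put $\varsigma=(n+2)(d-2)$, and let $\mathcal R$ be the Jacobian ring. By \cite{Gr69},
\[
\dim V^i=\dim\mathcal R_{\varsigma/2-id},\qquad s=\dim\mathcal R_d.
\]
The Hilbert series of $\mathcal R$ is $(1+t+\dots+t^{d-2})^{n+2}$. Its coefficients are positive in degrees $0,\dots,\varsigma$, symmetric and unimodal. So \eqref{range} has the following consequences.
\begin{itemize}
\item If $n$ is odd, then $V^{3/2}\neq0$, and $s\leq h:=\dim V^{1/2}$ because $d\leq(\varsigma-d)/2$.
\item If $n$ is even, then $V^0$, $V^1$ and $V^2$ are non-zero.
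\end{itemize}
In both cases (M3) holds.

\subsection{Condition (P)}\label{s6.2}
Let $\fu$ be as in (P). Split the Hodge filtration by a cocharacter of the parabolic subgroup. Then $\fu$ has weights at most $1$. The parabolic is the stabilizer of a flag of isotropic subspaces $U_k$, and $\det\fu$ is a positive rational combination of the characters $\det U_k$. Hence some non-zero member $U$ of the flag has $\deg U\geq0$. The subspace $U$ is graded, and $\fu$ contains the image of $U\otimes U^\perp$ in $\fm$.

Suppose that $n$ is even. The space $U^\perp$ has a non-zero vector of weight $0$, because $U^0$ is isotropic in $V^0$. Taking exterior products shows that $U$ has no weight $\geq2$ and that $\dim U^1\leq1$. Since $\deg U\geq0$, it follows that $U^{-2}=0$ and that $U$ has a vector of weight $0$ or $1$. Then $V^2\subset U^\perp$, and we obtain a non-zero element of $\fu$ of weight at least $2$. So no such $\fu$ exists, and (P) holds.

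Suppose that $n$ is odd. As $\mathrm{Sym}^2U\subset\fu$, the weights of $U$ are at most $1/2$. As $\deg U\geq0$, we have $\alpha:=\dim U^{1/2}>0$. So the weights of $U^\perp$ are also at most $1/2$, and $U$ contains $V^{-3/2}\neq0$. Put $\beta=\dim U^{-1/2}$. Then $\deg U\geq0$ gives $\alpha\geq\beta+3$. The weight $1/2$ part of $U^\perp$ has dimension $h-\beta\geq\alpha$. Therefore
\[
\dim(\fu\cap F^1)\geq\alpha(h-\beta)-\binom{\alpha}{2}\geq\frac{(\beta+3)(h-\beta)}{2}\geq\frac{3h}{2}>s.
\]
This proves (P).

\subsection{Open image and Tate classes}\label{s6.3}
Apply Theorem \ref{main1}(ii) with $f_1=[K:\Q]$. All but finitely many of the points in Theorem \ref{main2} are $p$-generic. At such a point, the Lie algebra of the Zariski closure of the image in $\bG_{\Q_p}$ surjects onto $\operatorname{Lie}\bG_{\Q_p}$ modulo its centre. Its derived algebra is thus $\fm_{p,x}$. A linear Lie algebra and its algebraic hull have the same derived algebra, so the Lie algebra of the image itself contains $\fm_{p,x}$. The multiplier is the $(-n)$-th power of the cyclotomic character, which has infinite image. This proves (i).

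The cohomology of $X$ is the sum of $V$ and the span of the powers of the hyperplane class. By (i), a Tate class on $X^k$ is invariant under $\mathrm{Sp}(V)$ or $\mathrm{SO}(V)$. By classical invariant theory, the invariants in $V^{\otimes j}$ are generated by the intersection form, for all $j$ in the symplectic case and for $j<b$ in the orthogonal case. That form is the primitive component of the diagonal, which is algebraic. This proves (ii).\qed

\begin{thebibliography}{BKU24}

\bibitem[AK00]{AK00} D.~Abramovich, K.~Karu, \emph{Weak semistable reduction in characteristic 0}, Invent. Math. 139 (2000).

\bibitem[ALT18]{ALT18} K.~Adiprasito, G.~Liu, M.~Temkin, \emph{Semistable reduction in characteristic 0}, arXiv:1810.03131.

\bibitem[An92]{An92} Y.~Andr\'e, \emph{Mumford--Tate groups of mixed Hodge structures and the theorem of the fixed part}, Compositio Math. 82 (1992).

\bibitem[BT19]{BT19} B.~Bakker, J.~Tsimerman, \emph{The Ax--Schanuel conjecture for variations of Hodge structures}, Invent. Math. 217 (2019).

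\bibitem[BBU26]{BBU26} G.~Baldi, G.~Binyamini, D.~Urbanik, \emph{Algebraic Hodge generic points are dense}, arXiv:2606.08882.

\bibitem[BKU24]{BKU24} G.~Baldi, B.~Klingler, E.~Ullmo, \emph{On the distribution of the Hodge locus}, Invent. Math. 235 (2024).

\bibitem[Be86]{Be86} A.~Beauville, \emph{Le groupe de monodromie des familles universelles d'hypersurfaces et d'intersections compl\`etes}, Lecture Notes in Math. 1194 (1986).

\bibitem[BH26]{BH26} G.~B\"ockle, C.-Y.~Hui, \emph{On coefficients, potentially abelian quotients, and residual irreducibility of compatible systems}, arXiv:2602.16452.

\bibitem[BoT71]{BoT71} A.~Borel, J.~Tits, \emph{\'El\'ements unipotents et sous-groupes paraboliques de groupes r\'eductifs I}, Invent. Math. 12 (1971).

\bibitem[Ca23]{Ca23} A.~Cadoret, \emph{Degeneration locus of $\Q_p$-local systems: conjectures}, Expo. Math. 41 (2023).

\bibitem[CT13]{CT13} A.~Cadoret, A.~Tamagawa, \emph{A uniform open image theorem for $\ell$-adic representations II}, Duke Math. J. 162 (2013).

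\bibitem[De71]{De71} P.~Deligne, \emph{Th\'eorie de Hodge II}, Publ. Math. IH\'ES 40 (1971).

\bibitem[De74]{De74} P.~Deligne, \emph{La conjecture de Weil I}, Publ. Math. IH\'ES 43 (1974).

\bibitem[Fa02]{Fa02} G.~Faltings, \emph{Almost \'etale extensions}, Ast\'erisque 279 (2002).

\bibitem[Gr69]{Gr69} P.~Griffiths, \emph{On the periods of certain rational integrals I, II}, Ann. of Math. 90 (1969).

\bibitem[Hu13]{Hu13} C.-Y.~Hui, \emph{Monodromy of Galois representations and equal-rank subalgebra equivalence}, Math. Res. Lett. 20 (2013).

\bibitem[HZ24]{HZ24} J.~Huryn, Y.~Zhang, \emph{Transport of Zariski density in compatible collections of $G$-representations}, arXiv:2411.08259.

\bibitem[HK94]{HK94} O.~Hyodo, K.~Kato, \emph{Semi-stable reduction and crystalline cohomology with logarithmic poles}, Ast\'erisque 223 (1994).

\bibitem[Ke07]{Ke07} K.~Kedlaya, \emph{Semistable reduction for overconvergent $F$-isocrystals I}, Compos. Math. 143 (2007).

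\bibitem[LV20]{LV20} B.~Lawrence, A.~Venkatesh, \emph{Diophantine problems and $p$-adic period mappings}, Invent. Math. 221 (2020).

\bibitem[MM64]{MM64} H.~Matsumura, P.~Monsky, \emph{On the automorphisms of hypersurfaces}, J. Math. Kyoto Univ. 3 (1964).

\bibitem[MP12]{MP12} D.~Maulik, B.~Poonen, \emph{N\'eron--Severi groups under specialization}, Duke Math. J. 161 (2012).

\bibitem[Ni08]{Ni08} W.~Nizio{\l}, \emph{Semistable conjecture via $K$-theory}, Duke Math. J. 141 (2008).

\bibitem[Ri67]{Ri67} R.~Richardson, \emph{A rigidity theorem for subalgebras of Lie and associative algebras}, Illinois J. Math. 11 (1967).

\bibitem[Sa72]{Sa72} N.~Saavedra Rivano, \emph{Cat\'egories tannakiennes}, Lecture Notes in Math. 265 (1972).

\bibitem[Se81]{Se81} J.-P.~Serre, \emph{Lettres \`a Ken Ribet du 1/1/1981 et du 29/1/1981}, {\OE}uvres IV, no.~133.

\bibitem[Se98]{Se98} J.-P.~Serre, \emph{Abelian $\ell$-adic representations and elliptic curves}, A K Peters, 1998.

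\bibitem[Te85]{Te85} T.~Terasoma, \emph{Complete intersections with middle Picard number 1 defined over $\Q$}, Math. Z. 189 (1985).

\bibitem[Ts99]{Ts99} T.~Tsuji, \emph{$p$-adic \'etale cohomology and crystalline cohomology in the semi-stable reduction case}, Invent. Math. 137 (1999).

\end{thebibliography}

\end{document}
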